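# Invisible admittivities and the sharp Hölder threshold in the planar complex Calderón problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an explicit nonconstant, uniformly elliptic, scalar complex conductivity in the plane that has the same Dirichlet-to-Neumann map as the constant 1. It is Hölder continuous of every order below 1/2 and can be taken arbitrarily close to 1. Thus the Astala–Päivärinta theorem is false for complex conductivities. More generally, every Lipschitz conductivity has such invisible perturbations. Conversely, we prove uniqueness and logarithmic stability for complex conductivities in $C^\alpha$ for every $\alpha>1/2$.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$ be a bounded Lipschitz domain. An *admittivity* is a function $\gamma\in L^\infty(\Omega;\mathbb C)$ with $\operatorname{ess\,inf}\operatorname{Re}\gamma>0$. Its Dirichlet-to-Neumann map $\Lambda_\gamma:H^{1/2}(\partial\Omega)\to H^{-1/2}(\partial\Omega)$ is given by the symmetric bilinear form
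$$\langle\Lambda_\gamma u|_{\partial\Omega},\psi|_{\partial\Omega}\rangle=\int_\Omega\gamma\nabla u\cdot\nabla\psi ,\qquad u,\psi\in H^1(\Omega),\quad \operatorname{div}(\gamma\nabla u)=0 .$$
This is the model of impedance tomography with alternating current. Beretta and Francini [BF] point out the open problem of whether $\Lambda_\gamma$ determines a general admittivity, uniquely and stably. They solve it for admittivities that are constant on the pieces of a known finite partition.

### Previous results

In the plane, Astala and Päivärinta [AP] proved uniqueness for all *real* admittivities. For complex ones, Francini [F] treated regular coefficients with small imaginary part, and Bukhgeim [Bu] removed the smallness condition. The best general results I know cover Lipschitz admittivities (Lakshtanov, Tejero and Vainberg [LTV]) and, through the Schrödinger equation, the class $W^{2,p}$ with $p>4/3$ (Blåsten, Tzou and Wang [BTW]).

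For $n=3$, a recent preprint [O] gives nonuniqueness for bounded measurable real conductivities. For $n\ge3$, Chen, Jiang, Liu and Tao [CJLT] obtain nonuniqueness in $W^{s,p}$ with $sp<1/2$, and uniqueness for real $C^\alpha$ conductivities with $\alpha>\sqrt3-1$; see also Liu [L].

To my knowledge, for uniformly elliptic scalar coefficients and full data, no counterexample was known in the plane, and no continuous counterexample was known in any dimension.

### New results

In Theorems 1 and 2, $\Omega\subset\mathbb R^2=\mathbb C$.

**Theorem 1 (invisibility below 1/2).** *Let $\gamma_0$ be an admittivity that is Lipschitz on some nonempty open set $U\subset\Omega$. For every sufficiently small closed disc in $U$ there is a sequence of admittivities $\gamma_J\neq\gamma_0$, equal to $\gamma_0$ outside that disc, such that*
$$\Lambda_{\gamma_J}=\Lambda_{\gamma_0}.$$
*For every $\alpha\in(0,1/2)$, the differences $\gamma_J-\gamma_0$ belong to $C^\alpha(\overline\Omega)$ and tend to zero in that space as $J\to\infty$.*

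**Theorem 2 (uniqueness and stability above 1/2).** *Let $1/2<\alpha\le1$ and $M\geq1$. Suppose that $\gamma,\tilde\gamma$ have $C^\alpha(\overline\Omega)$ norms at most $M$ and real parts at least $1/M$. Put $\varepsilon=\|\Lambda_\gamma-\Lambda_{\tilde\gamma}\|_{H^{1/2}\to H^{-1/2}}$. If $\varepsilon=0$, then $\gamma=\tilde\gamma$. If $0<\varepsilon\le1/2$, then*
$$\|\gamma-\tilde\gamma\|_{L^\infty(\Omega)}\le C|\log\varepsilon|^{-\vartheta},$$
*where $\vartheta=\vartheta(\alpha)>0$ and $C=C(\Omega,\alpha,M)$.*

So the critical Hölder exponent is exactly $1/2$. The endpoint class $C^{1/2}$ itself is not decided here. Theorem 2 contains both the Lipschitz class and $W^{2,p}$, $p>4/3$. Theorem 1 applied to $\gamma_0=1+i\omega$, with $\omega>0$ as small as we like, gives counterexamples with positive conductivity and positive permittivity.

**The explicit example.** For $\gamma_0=1$ and $\Omega$ containing the closed unit disc $\overline{\mathbb D}$, the construction reads as follows. Put
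$$d_j=\lceil j\log^2j\rceil,\qquad k_j=\sum_{l=2}^{j-1}d_l,\qquad r_j=\exp\Big(-3\sum_{l\ge j-1}\frac1{d_l}\Big). \tag{1}$$
Fix a large integer $J$, and let $c_J=1$ and $c_{j+1}=c_jr_{j+1}^{-d_j}$. Define holomorphic functions on $\mathbb D$ by
$$f_1=\sum_{j\ge J,\ j\text{ odd}}c_jz^{k_j},\qquad f_2=\sum_{j\ge J,\ j\text{ even}}c_jz^{k_j},\qquad h=\int_0^z(f_1f_2'-f_2f_1')\,dz. \tag{2}$$
Then
$$\gamma=\left(\frac{|f_1|^2+|f_2|^2+2i\operatorname{Im}h}{|f_1|^2+|f_2|^2-2i\operatorname{Im}h}\right)^2\ \text{ for }0<|z|<1,\qquad\gamma=1\ \text{ elsewhere}, \tag{3}$$
satisfies $\Lambda_\gamma=\Lambda_1$.

The example also has a consequence in every dimension.

**Corollary 3.** *Let $\Omega\subset\mathbb R^n$, $n\ge2$, and let $\Sigma\subset\partial\Omega$ be a compact set whose convex hull does not contain $\Omega$. There are two distinct admittivities in $\bigcap_{\alpha<1/2}C^\alpha(\overline\Omega)$ whose forms $\langle\Lambda f,g\rangle$ agree for all $f,g$ supported in $\Sigma$.*

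### Methods and credit

Lemma 4 below is a form of the classical twofold Moutard transformation. See Taimanov and Tsarev [TT], and Grinevich and Novikov [GN] for conductivities. Such transformations normally change the coefficient everywhere. The new point is to use seed solutions that blow up along an entire circle, in such a way that the transformation tends to the identity there. Their cascade of increasing frequencies is inspired by the counterexamples to unique continuation of Pliś [P] and Miller [M].

Theorem 2 uses the first-order system of Brown and Uhlmann [BU] and Bukhgeim's quadratic phase, with its Fourier multiplier interpretation [AFR]. We mollify the coefficient, as in [PPU], and average over a parameter, as Haberman and Tataru do [HT]. The exponent $1/2$ is reached by measuring the two components of the solution in different norms.

### Notation

We write $\partial=\partial_z$ and $\bar\partial=\partial_{\bar z}$. Let $\mathcal C$ and $\overline{\mathcal C}$ be convolution with $1/(\pi z)$ and $1/(\pi\bar z)$. They are right inverses of $\bar\partial$ and $\partial$. Put $\mathcal S=\partial\mathcal C$ and $\overline{\mathcal S}=\bar\partial\overline{\mathcal C}$. Functions on a disc $D$ are extended by zero when these operators are applied.

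We use the following standard facts [AIM, Chapter 4]. The operators $\mathcal C,\overline{\mathcal C}$ are bounded $L^\infty(D)\to C^{1/2}(\overline D)$ and $L^2(D)\to H^1(D)$. The operators $\mathcal S,\overline{\mathcal S}$ are bounded on $L^2$.

## 2. A transformation of the conductivity equation

Let $*dz=-i\,dz$ and $*d\bar z=i\,d\bar z$, so that $d\psi\wedge *du=\nabla\psi\cdot\nabla u\,dx_1\wedge dx_2$. For a continuous function $\gamma$, a *$\gamma$-pair* is a pair $(u,v)$ of complex $C^1$ functions with
$$dv=\gamma*du.$$
On a disc, a $C^1$ function $u$ is the first member of a $\gamma$-pair exactly when $\operatorname{div}(\gamma\nabla u)=0$.

Let $(a_1,b_1)$, $(a_2,b_2)$ and $(u,v)$ be $\gamma$-pairs on a disc. Since $d\psi\wedge*du$ is symmetric in $\psi$ and $u$, the right sides of
$$d\rho=b_1da_2-b_2da_1,\qquad d\sigma=a_1db_2-a_2db_1,\qquad d\omega_s=a_sdv+b_sdu\quad(s=1,2) \tag{4}$$
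are closed. They therefore have $C^1$ primitives $\rho,\sigma,\omega_1,\omega_2$. Put $W=a_1b_2-a_2b_1$. Then $dW=d\sigma-d\rho$, and we choose the constants of integration so that $\sigma-\rho=W$.

**Lemma 4.** *Put $X=a_2\omega_1-a_1\omega_2$ and $Y=b_2\omega_1-b_1\omega_2$. On the set where $\rho\sigma\ne0$, the functions*
$$\hat u=u-X/\rho,\qquad \hat v=v-Y/\sigma$$
*form a $\hat\gamma$-pair for $\hat\gamma=\gamma\rho^2/\sigma^2$.*

*Proof.* By (4),
$$dX=\omega_1da_2-\omega_2da_1-W\,du,\qquad dY=\omega_1db_2-\omega_2db_1+W\,dv .$$
Hence
$$\begin{aligned}
\rho^2d\hat u&=\rho\sigma\,du-(\rho\omega_1-Xb_1)\,da_2+(\rho\omega_2-Xb_2)\,da_1,\\
\sigma^2d\hat v&=\rho\sigma\,dv-(\sigma\omega_1-Ya_1)\,db_2+(\sigma\omega_2-Ya_2)\,db_1 .
\end{aligned}$$
The coefficients in the two lines agree, because $Ya_s-Xb_s=W\omega_s=(\sigma-\rho)\omega_s$. Therefore $\sigma^2d\hat v=\gamma\rho^2*d\hat u$. ∎

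## 3. Proof of Theorem 1

Translate and dilate so that the given disc is $\overline{\mathbb D}$. If the original disc was small enough, then near $\overline{\mathbb D}$
$$\gamma_0=\gamma_0(0)e^{2\phi},\qquad\phi(0)=0,\qquad|\nabla\phi|\le\delta,$$
where $\delta$ is a small absolute constant fixed below.

In this section "pair" means $e^{2\phi}$-pair, and $r=|z|$. In Steps 1–5 all constants are independent of $\delta$, of $J$ and of the indices.

### Step 1. The power series

By (1), $r_j\uparrow1$ and
$$k_j\asymp j^2\log^2j,\qquad k_{j+1}-k_j=d_j\asymp k_j/j,\qquad k_j^{1/2}\le Cd_j .$$
In particular $\log(k_{j+1}/k_j)\le C/j$, so $|\log(k_l/k_j)|\le C|\log(l/j)|$. It follows that
$$(k_l/k_j)^{\pm1}\le(1+|l-j|)^C,\qquad|k_l-k_j|\le Cd_j(1+|l-j|)^C. \tag{5}$$

Take $J$ so large that $r_{J+1}\ge1/2$. Cover $\mathbb D\setminus\{0\}$ by the sets
$$A_J=\{0<r\le r_{J+1}\},\qquad A_j=\{r_j\le r\le r_{j+1}\}\quad(j>J).$$
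For $l\geq J$ let $\mu_l=c_lr^{k_l}$. We have
$$\mu_{l+1}/\mu_l=(r/r_{l+1})^{d_l},\qquad (r_l/r_{l+1})^{d_{l-1}}=e^{-3},$$
and $d_l$ is increasing. On $A_j$, therefore, the largest term is $\mu:=\mu_j$. Moreover $\mu_{l+1}/\mu_l\le e^{-3}$ for $l\ge j+1$, and $\mu_l/\mu_{l+1}\le e^{-3}$ for $l\le j-2$. Thus
$$\mu_l\le\min(1,2r)\,e^{3-3|l-j|}\mu\qquad\text{on }A_j,\quad l\ne j. \tag{6}$$
The factor $2r$ matters only on $A_J$, where it comes from $\mu_{J+1}/\mu_J\le r/r_{J+1}$.

The series (2) therefore converge in $\mathbb D$. By (6), the terms with $l\ne j$ and $l\equiv j \pmod 2$ have total size at most $2e^{-3}(1-e^{-6})^{-1}\mu<\mu/8$. Hence
$$|f_1|^2+|f_2|^2\ge\tfrac34\mu^2. \tag{7}$$
In all sums below, the exponential decay in (6) absorbs the polynomial factors in (5).

### Step 2. Analogues of $z^k$ and $\bar z^k$

Let $k\ge2$, and let $m_0,n_0$ be constants with $|m_0|+|n_0|=1$. For small $\delta$, a Neumann series solves
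$$m=m_0-\mathcal C\big((\bar z/z)^{k-1}(\partial\phi)\,n\big),\qquad n=n_0-\overline{\mathcal C}\big((z/\bar z)^{k-1}(\bar\partial\phi)\,m\big)$$
on $\mathbb D$. Uniformly in $k$,
$$\|m-m_0\|_{C^{1/2}}+\|n-n_0\|_{C^{1/2}}\le C\delta. \tag{8}$$

The functions $A=z^{k-1}m$ and $B=\bar z^{k-1}n$ satisfy $\bar\partial A=-(\partial\phi)B$ and $\partial B=-(\bar\partial\phi)A$. Hence
$$\bar\partial(e^{-\phi}A)=\partial(e^{-\phi}B),\qquad \bar\partial(e^{\phi}A)=-\partial(e^{\phi}B).$$
Write $F=mz^k$, $G=n\bar z^k$ and $\zeta=dz/z$. The last identities show that there is a pair $(u,v)$, vanishing at $0$, with
$$du=ke^{-\phi}(F\zeta+G\bar\zeta),\qquad dv=-ike^{\phi}(F\zeta-G\bar\zeta). \tag{9}$$
Call it the *block* of degree $k$ and type $(m_0,n_0)$.

Integrate (9) along the segment from $0$ to $z$. The $C^{1/2}$ seminorms of $e^{\pm\phi}m$ and $e^{\pm\phi}n$ are $O(\delta)$, and $\int_0^1(1-t)^{1/2}\,d(t^k)\le k^{-1/2}$. Therefore
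$$\begin{aligned}u&=e^{-\phi}(F+G)+O(\delta k^{-1/2}r^{k+1/2}),\\ v&=-ie^{\phi}(F-G)+O(\delta k^{-1/2}r^{k+1/2}).\end{aligned} \tag{10}$$

Let $(u',v')$ be another block, of degree $k'$, with corresponding functions $F',G'$. Substituting (9) and (10) gives the key cancellation:
$$\begin{aligned}(u\,dv'+v\,du')-(u'dv+v'du)={}&-2i(k'-k)(FF'\zeta-GG'\bar\zeta)\\&+O\Big(\delta\Big(\frac{k'}{\sqrt k}+\frac{k}{\sqrt{k'}}\Big)r^{k+k'-1/2}\Big).\end{aligned} \tag{11}$$

### Step 3. The seed solutions

Define each of the pairs $(a_1,b_1)$ and $(a_2,b_2)$ as the sum over $l\ge J$ of $c_l$ times a block of degree $k_l$. The types are:

- for $(a_1,b_1)$, type $(1,0)$ when $l$ is odd and $(0,-1)$ when $l$ is even;
- for $(a_2,b_2)$, type $(0,1)$ when $l$ is odd and $(1,0)$ when $l$ is even.

The series converge in $C^1_{\rm loc}(\mathbb D)$. On $A_j$,
$$|a_s|+|b_s|\le C\mu,\qquad|\nabla a_s|+|\nabla b_s|\le Ck_j\mu/r. \tag{12}$$
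By (8) and (10), up to errors $O(\delta\mu)$,
$$a_1=f_1-\bar f_2,\quad b_1=-i(f_1+\bar f_2),\quad a_2=f_2+\bar f_1,\quad b_2=-i(f_2-\bar f_1).$$
Using (7) and taking $\delta$ small, we obtain
$$W=2i(|f_1|^2+|f_2|^2)+O(\delta\mu^2),\qquad|W|\ge\mu^2. \tag{13}$$

Define $\rho,\sigma$ by (4) with $\rho(0)=\sigma(0)=0$. Then $\sigma-\rho=W$. Put $H=\rho+\sigma$, so that
$$dH=(a_1db_2+b_1da_2)-(a_2db_1+b_2da_1).$$
This is the sum over $l,l'$ of $c_lc_{l'}$ times an expression (11) with $k=k_l$ and $k'=k_{l'}$.

Consider this sum on $A_j$. The main term in (11) vanishes when $l=l'$. When $l\ne l'$, at least one index differs from $j$, and (6) supplies a factor $2r$. By (5), the absolute values of the main terms sum to at most $Cd_j\mu^2$. The errors sum to at most $C\delta k_j^{1/2}r^{-1/2}\mu^2$. If every $(m,n)$ is replaced by its type, the main terms sum to $-2i(dh-d\bar h)$. Consequently,
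$$|\nabla H|\le Cd_jr^{-1/2}\mu^2,\qquad|dH+2i(dh-d\bar h)|\le C\delta d_jr^{-1/2}\mu^2. \tag{14}$$

To estimate $H$, integrate each expression (11) radially from $0$. This multiplies its bound by at most $Cr/(k_l+k_{l'})$. Summing as before, and using $d_j/k_j\asymp1/j$, gives
$$|H|\le Cj^{-1}r^{1/2}\mu^2\qquad\text{on }A_j. \tag{15}$$

### Step 4. The new admittivity

Let $\theta=H/W$ on $\mathbb D\setminus\{0\}$, and let $\theta=0$ elsewhere in $\mathbb C$. By (12)–(15),
$$|\theta|\le Cj^{-1}r^{1/2},\qquad|\nabla\theta|\le Cj^{-1}k_jr^{-1/2}\qquad\text{on }A_j. \tag{16}$$

Fix $\alpha<1/2$ and set $K_J=\sup_{j\ge J}k_j^\alpha/j$. Since $k_j\asymp j^2\log^2j$, the number $K_J$ is finite and tends to $0$ as $J\to\infty$. We claim that
$$\|\theta\|_{C^\alpha(\mathbb C)}\le CK_J. \tag{17}$$

Put $\lambda(z)=r/k_j$ on $A_j$, with either choice on a common boundary circle. Put $\lambda=0$ outside $\mathbb D\setminus\{0\}$. By (16), $|\theta|\le CK_J\lambda^\alpha$ everywhere.

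For $j>J$ the logarithmic width of $A_j$ is $3/d_{j-1}$, which is much larger than $1/k_j$. So for large $J$, the disc of radius $\lambda(z)$ about $z\in A_j$ lies in the union of $A_j$ and its neighbours. On that disc, (16) gives $|\nabla\theta|\le CK_J\lambda(z)^{\alpha-1}$.

Now take two points $z,z'$. If $|z-z'|\le\max(\lambda(z),\lambda(z'))$, use the gradient bound. Otherwise use the bound on $|\theta|$ at both points. In either case $|\theta(z)-\theta(z')|\le CK_J|z-z'|^\alpha$, which proves (17).

Define
$$\gamma_J=\gamma_0\Big(\frac{1-\theta}{1+\theta}\Big)^2 .$$
Since $|\theta|\le C/J$, this is an admittivity for large $J$. By (17), it has the regularity and convergence stated in Theorem 1.

We have $2\rho=W(\theta-1)$ and $2\sigma=W(\theta+1)$. Hence, on $\mathbb D\setminus\{0\}$,
$$\gamma_J=\gamma_0\rho^2/\sigma^2,\qquad|\rho|,|\sigma|\ge\mu^2/4. \tag{18}$$
When $\gamma_0=1$, all the error terms above vanish, and $\gamma_J$ is the function (3).

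### Step 5. The perturbation is not zero

Consider the circle $r=r_{j+1}$, where $\mu_j=\mu_{j+1}=\mu$. Applying (6) on both $A_j$ and $A_{j+1}$ gives
$$\mu_l\le e^{-3p(l)}\mu,\qquad p(l)=\operatorname{dist}(l,\{j,j+1\}).$$
In the sum
$$zh'(z)=\sum_{l\text{ odd},\ l'\text{ even}}(k_{l'}-k_l)\,c_lc_{l'}z^{k_l+k_{l'}},$$
the term with $\{l,l'\}=\{j,j+1\}$ has modulus $d_j\mu^2$.

For each $N\geq 1$, at most $N+1$ terms have $p(l)+p(l')=N$, and these have $|l-l'|\le N+1$. Also $(k_{j+t}-k_j)/d_j\to t$ for every fixed integer $t$. By (5) and dominated convergence,
$$\liminf_{j\to\infty}\ \min_{r=r_{j+1}}\frac{|zh'(z)|}{d_j\mu^2}\ge1-\sum_{N\ge1}(N+1)^2e^{-3N}>\frac34 .$$
For small $\delta$, (14) now shows that $dH\ne0$ on these circles when $j$ is large. Thus $\theta\not\equiv0$, and $\gamma_J\ne\gamma_0$.

### Step 6. The boundary maps are equal

Let $u\in H^1(\Omega)$ be any solution of $\operatorname{div}(\gamma_0\nabla u)=0$. Constants may now depend on $u$.

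Near $\overline{\mathbb D}$ we have $\Delta u=-2\nabla\phi\cdot\nabla u$. Interior $W^{2,p}$ estimates for the Laplacian show that $u$ is $C^1$ there. Complete it to a pair $(u,v)$ on a slightly larger disc, and define $\omega_s$ by (4) with $\omega_s(0)=0$.

Since $|\nabla\omega_s|\le C\sum_lc_lr^{k_l}$, radial integration gives
$$|\nabla\omega_s|\le C\mu,\qquad|\omega_s|\le C\sum_l\frac{r\mu_l}{k_l}\le\frac{Cr\mu}{k_j}\qquad\text{on }A_j .$$
Together with (4) and (12), this yields
$$|X|+|Y|\le\frac{Cr\mu^2}{k_j},\qquad|\nabla X|+|\nabla Y|\le C\mu^2,\qquad|\nabla\rho|+|\nabla\sigma|\le\frac{Ck_j\mu^2}{r} .$$

By (18), the functions $P=X/\rho$ and $R=Y/\sigma$ are $O(r/k_j)$ on $A_j$ and have bounded gradients on $\mathbb D\setminus\{0\}$. In particular they tend to zero at $0$ and at $\partial\mathbb D$. Extended by zero, they are Lipschitz functions with compact support in $\Omega$.

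Put $\hat u=u-P$. By Lemma 4 inside the disc, and trivially outside it,
$$\gamma_J*d\hat u=\gamma_0*du-\gamma_0(0)\,dR\qquad\text{a.e. in }\Omega .$$
Since $R$ has compact support, $\int_\Omega d\psi\wedge dR=0$ for every $\psi\in H^1(\Omega)$. Therefore
$$\int_\Omega\gamma_J\nabla\hat u\cdot\nabla\psi=\int_\Omega\gamma_0\nabla u\cdot\nabla\psi\qquad\text{for all }\psi\in H^1(\Omega).$$
So $\hat u$ solves the equation for $\gamma_J$ and has the same boundary voltage and current as $u$. Since $u$ was arbitrary, $\Lambda_{\gamma_J}=\Lambda_{\gamma_0}$. ∎

## 4. Proof of Theorem 2

This section is independent of Sections 2 and 3. By lowering $\alpha$, we may assume $\alpha\le3/4$. Put
$$\kappa=\frac{2\alpha-1}5\in\Big(0,\frac1{10}\Big],\qquad s=1-\kappa .$$
Fix a disc $D\supset\overline\Omega$ centred at $0$. Unlabelled norms are $L^2(D)$ norms, and $H^1$ means $H^1(D)$. For $f$ defined on $D$, $\|f\|_{H^{-s}}$ is the $H^{-s}(\mathbb C)$ norm of its extension by zero.

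For $y\in D$ and large $\tau$, set
$$\Phi(z)=\tfrac{i\tau}2(z-y)^2,\qquad E=E_y=e^{\Phi-\bar\Phi}=e^{i\tau\operatorname{Re}((z-y)^2)}.$$

**Lemma 5.** *Let $f\in L^\infty(D)$ and $g_1,g_2\in H^1$. Then*
$$\int_D\|E_yf\|_{H^{-s}}^2\,dy\le C\tau^{-2s}\|f\|^2, \tag{19}$$
$$\Big|\int_Dfg_1g_2\Big|\le C\|f\|_{H^{-s}}\|g_1\|_{H^1}\|g_2\|_{H^1}, \tag{20}$$
$$\|\overline{\mathcal C}(fg_1)\|\le C\|f\|_{H^{-s}}\|g_1\|_{H^1}. \tag{21}$$

*Proof.* We have $|\widehat{E_yf}(\xi)|=|\widehat{E_0f}(\xi+2\tau\bar y)|$. Since $s<1$,
$$\sup_\xi\int_D|\xi-2\tau\bar y|^{-2s}\,dy\le C\tau^{-2s}.$$
Fubini's and Plancherel's theorems now give (19).

Extend $g_1,g_2$ boundedly to $H^1(\mathbb C)$, with a fixed compact support. By the Sobolev and Hölder inequalities, their product lies in $W^{1,p}(\mathbb C)$ for $p=2/(2-s)<2$, with norm at most $C\|g_1\|_{H^1}\|g_2\|_{H^1}$. This space embeds in $H^s(\mathbb C)$, which gives (20).

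Finally, for $\psi\in L^2(D)$ we have $\int_D\psi\,\overline{\mathcal C}(fg_1)=-\int_Dfg_1\overline{\mathcal C}\psi$. So (21) follows from (20). ∎

**Proposition 6.** *Let $\phi\in C^\alpha(\mathbb C)$ be bounded and complex valued. For all large $\tau$ there are a function $g=e^{-\phi}+O(\tau^{-2\alpha})$, independent of $y$, and a set $Z\subset D$ with $|Z|\le C\tau^{-2\kappa}$, with the following property.*

*For each $y\in D\setminus Z$, the equation $\operatorname{div}(e^{2\phi}\nabla u)=0$ has a solution in $D$ with $\|u\|_{H^1}\le e^{C\tau}$ and*
$$\partial u=ge^{\Phi}m,\qquad\bar\partial u=ge^{\bar\Phi}n,\qquad m=m_1+m_2,$$
*where*
$$\|m_1-1\|_{H^1}+\tau\|m_2\|\le C\tau^{-3\kappa},\qquad\|n\|\le C\tau^{2\kappa-\alpha}. \tag{22}$$
*The constants, and the lower bound on $\tau$, depend only on $D$, $\alpha$ and a bound for $\|\phi\|_{C^\alpha}$.*

*Proof.* **Reduction to a system.** Let $\phi_\tau$ be a mollification of $\phi$ at scale $1/\tau$. Put
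$$\nu=\tanh(\phi-\phi_\tau),\qquad g=e^{-\phi_\tau}(1-\nu)=\frac{e^{-\phi}}{\cosh(\phi-\phi_\tau)},\qquad Q=\tau^{1-\alpha}.$$
Then
$$|\nabla\phi_\tau|+\tau|\nu|\le CQ,\qquad e^{2\phi}g=e^{\phi_\tau}(1+\nu).$$

Suppose that $A,B\in L^2(D)$ satisfy, in the sense of distributions,
$$\begin{aligned}
\bar\partial A+\partial(\nu B)+(\partial\phi_\tau)B+\nu(\bar\partial\phi_\tau)A&=0,\\
\partial B+\bar\partial(\nu A)+(\bar\partial\phi_\tau)A+\nu(\partial\phi_\tau)B&=0.
\end{aligned} \tag{23}$$
Multiply the difference of these equations by $e^{-\phi_\tau}$ and their sum by $e^{\phi_\tau}$. The results are
$$\bar\partial(gA)=\partial(gB),\qquad\bar\partial(e^{2\phi}gA)+\partial(e^{2\phi}gB)=0 .$$
The first identity gives a function $u\in H^1$ of mean zero with $\partial u=gA$ and $\bar\partial u=gB$. The second says that $\operatorname{div}(e^{2\phi}\nabla u)=0$.

Substitute $A=e^\Phi m$ and $B=e^{\bar\Phi}n$, and put
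$$q_1=\partial\phi_\tau+\Phi'\nu,\qquad q_2=\bar\partial\phi_\tau+\overline{\Phi'}\nu .$$
Both are $O(Q)$ on $D$. The system (23) becomes
$$\begin{aligned}
-\bar\partial m&=\partial(\nu\bar En)+\bar Eq_1n+\nu(\bar\partial\phi_\tau)m,\\
-\partial n&=\bar\partial(\nu Em)+Eq_2m+\nu(\partial\phi_\tau)n .
\end{aligned}$$
It therefore suffices to find $(m_1,m_2,n)\in H^1\times L^2\times L^2$ such that, with $m=m_1+m_2$,
$$\begin{aligned}
m_1&=1-\mathcal C\big(\bar Eq_1n+\nu(\bar\partial\phi_\tau)m\big),\\
m_2&=-\mathcal S(\nu\bar En),\\
n&=-\overline{\mathcal S}(\nu Em)-\overline{\mathcal C}\big(Eq_2m_1+Eq_2m_2+\nu(\partial\phi_\tau)n\big).
\end{aligned} \tag{24}$$

**The exceptional set.** We can write $q_2=p_0+\bar yp_1$, where $p_0,p_1$ are $O(Q)$ and independent of $y$. By (19) and Chebyshev's inequality,
$$\|E_yq_2\|_{H^{-s}}\le\eta:=Q\tau^{-s+\kappa}=\tau^{2\kappa-\alpha} \tag{25}$$
for all $y$ outside a set $Z$ of measure at most $C\tau^{-2\kappa}$. Fix such a $y$.

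**Solving the system.** Write (24) as $x=(1,0,0)+Tx$ with $T$ linear. For $x=(m_1,m_2,n)$, set
$$N_1(x)=\|m_1\|_{H^1}+\tau\|m_2\|,\qquad N_2(x)=\|n\|.$$
Estimate $\overline{\mathcal C}(Eq_2m_1)$ by (21) and (25). Estimate every other term by the supremum of its coefficient, noting that $|\nu||\nabla\phi_\tau|\le C\tau^{1-2\alpha}=C\tau^{-5\kappa}$ and $Q/\tau\le\eta$. This gives
$$\begin{aligned}N_1(Tx)&\le C\big(QN_2(x)+\tau^{-5\kappa}N_1(x)\big),\\ N_2(Tx)&\le C\big(\eta N_1(x)+\tau^{-5\kappa}N_2(x)\big).\end{aligned} \tag{26}$$

Now $Q\eta=\tau^{-3\kappa}$. So in the norm $N_1+(Q/\eta)^{1/2}N_2$, the operator $T$ has norm $O(\tau^{-3\kappa/2})$. For large $\tau$, a Neumann series solves (24) with $N_1(x)\le C$.

The second inequality in (26) then gives $\|n\|\le C\eta$. Inserting this in the first gives the rest of (22). The bound on $\|u\|_{H^1}$ follows from Poincaré's inequality. ∎

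### Completion of the proof

Extend $\phi=\frac12\log\gamma$ and $\tilde\phi=\frac12\log\tilde\gamma$ (principal branch) to bounded $C^\alpha$ functions on $\mathbb C$ with controlled norms. The extensions need not agree outside $\Omega$.

Let $u$ be given by Proposition 6 for $\phi$. Apply the proposition also to $z\mapsto\tilde\phi(\bar z)$, with centre $\bar y$, and reflect back. For $y$ outside a second set of measure $O(\tau^{-2\kappa})$, this gives a solution $\tilde u$ for $\tilde\gamma$ with
$$\bar\partial\tilde u=\tilde ge^{-\bar\Phi}\tilde m,\qquad\partial\tilde u=\tilde ge^{-\Phi}\tilde n,$$
where $\tilde m=\tilde m_1+\tilde m_2$ and $\tilde n$ satisfy (22).

Put
$$w_\tau=1_\Omega(\gamma-\tilde\gamma)g\tilde g,\qquad w=1_\Omega(\gamma-\tilde\gamma)e^{-\phi-\tilde\phi}.$$
These functions are bounded and independent of $y$, and $|w_\tau-w|\le C\tau^{-2\alpha}$. By (19),
$$\|E_yw_\tau\|_{H^{-s}}\le\tau^{-1+2\kappa} \tag{27}$$
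outside a third set of measure $O(\tau^{-2\kappa})$. Let $G\subset D$ be the complement of the three exceptional sets, and let $y\in G$.

The symmetry of the boundary maps gives Alessandrini's identity
$$\int_\Omega(\gamma-\tilde\gamma)\nabla u\cdot\nabla\tilde u=\langle(\Lambda_\gamma-\Lambda_{\tilde\gamma})u,\tilde u\rangle .$$
Since $\nabla u\cdot\nabla\tilde u=2(\partial u\,\bar\partial\tilde u+\bar\partial u\,\partial\tilde u)$, it follows that
$$\Big|\int w_\tau\big(Em\tilde m+\bar En\tilde n\big)\Big|\le\varepsilon e^{C\tau}.$$

Expand
$$m\tilde m-1=(m_1-1)\tilde m_1+(\tilde m_1-1)+m_2\tilde m+m_1\tilde m_2 .$$
We bound the resulting contributions to the integral.

- By (20), (22) and (27), the first two terms contribute $O(\tau^{-1+2\kappa}\tau^{-3\kappa})=O(\tau^{-1-\kappa})$.
- By Cauchy–Schwarz and (22), the last two contribute $O(\tau^{-1-3\kappa})$.
- Likewise, the term $n\tilde n$ contributes $O(\tau^{4\kappa-2\alpha})=O(\tau^{-1-\kappa})$.

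Thus the operator $U_\tau f(y)=\frac\tau\pi\int E_yf$ satisfies
$$|U_\tau w_\tau(y)|\le C\tau^{-\kappa}+\varepsilon e^{C\tau}\qquad(y\in G). \tag{28}$$

By the Fresnel integral, $U_\tau$ is the Fourier multiplier $\exp(-i(\xi_1^2-\xi_2^2)/(4\tau))$. In particular it is unitary on $L^2(\mathbb C)$.

Since $\Omega$ is Lipschitz and $\alpha>1/2$, we have $\|w(\cdot+t)-w\|_{L^2(\mathbb C)}\le C|t|^{1/2}$. Hence $\|w\|_{H^{1/4}(\mathbb C)}\le C$. Using $|e^{it}-1|\le2|t|^{1/8}$ for real $t$, we get
$$\|U_\tau w_\tau-w\|_{L^2(\mathbb C)}\le C\tau^{-2\alpha}+C\tau^{-1/8}\le C\tau^{-\kappa}.$$
Combine this with (28) on $G$, and use the boundedness of $w$ on $D\setminus G$. We obtain
$$\|\gamma-\tilde\gamma\|_{L^2(\Omega)}\le C\|w\|\le C\tau^{-\kappa}+\varepsilon e^{C_1\tau}\qquad(\tau\ge\tau_0).$$

If $\varepsilon=0$, let $\tau\to\infty$ to conclude that $\gamma=\tilde\gamma$.

If $\varepsilon>0$ is small, take $\tau=|\log\varepsilon|/(2C_1)$. This gives $\|\gamma-\tilde\gamma\|_{L^2(\Omega)}\le C|\log\varepsilon|^{-\kappa}$. For the remaining $\varepsilon\le1/2$, the same bound holds after increasing $C$. Finally, the interpolation inequality
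$$\|f\|_{L^\infty(\Omega)}\le C\|f\|_{L^2(\Omega)}^{\alpha/(1+\alpha)}\|f\|_{C^\alpha(\overline\Omega)}^{1/(1+\alpha)}$$
proves the theorem with $\vartheta=\kappa\alpha/(1+\alpha)$. ∎

## 5. Failure of unique continuation and proof of Corollary 3

Let $\gamma$ be the function (3), and return to the notation of Section 3. Apply Lemma 4 with $u=v=0$, $\omega_1=0$ and $\omega_2=1$. It shows that $(a_1/\rho,\,b_1/\sigma)$ is a $\gamma$-pair in $\mathbb D\setminus\{0\}$.

On $A_j$ with $j>J$, both functions and their gradients are $O(k_j/\mu)$. This tends to zero as $j\to\infty$, because
$$\mu(r_{j+1})/\mu(r_j)=e^{3k_j/d_{j-1}}\ge e^{cj}.$$
So the pair extends by zero to a $C^1$ pair on $\mathbb C\setminus\{0\}$.

Thus $w=a_1/\rho$ solves $\operatorname{div}(\gamma\nabla w)=0$ in $\mathbb C\setminus\{0\}$ and vanishes for $|z|\ge1$. In the punctured disc it is real analytic and not identically zero. Hence unique continuation fails for this scalar equation.

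We deduce Corollary 3 by a device used for anisotropic metrics by Daudé, Kamran and Nicoleau [DKN].

Some point of $\Omega$ is strictly separated from $\Sigma$ by a hyperplane. We can therefore choose a solid cylinder, congruent to a large disc times $\mathbb R^{n-2}$, with three properties: its interior meets $\Omega$, its closure misses $\Sigma$, and its axis misses $\overline\Omega$. After a similarity it is $\mathbb D\times\mathbb R^{n-2}$.

Regard $\gamma$ and $w$ as functions on $\mathbb R^n$ that are independent of the last $n-2$ variables. Put $V=1+tw$ with $t\ne0$ small. Then $V\in C^1(\overline\Omega)$, and $V^2\gamma$ is an admittivity different from $\gamma$. Both lie in $C^\alpha(\overline\Omega)$ for every $\alpha<1/2$.

For $u,\psi\in H^1(\Omega)$ with traces supported in $\Sigma$,
$$\int_\Omega V^2\gamma\,\nabla\frac uV\cdot\nabla\frac\psi V=\int_\Omega\gamma\nabla u\cdot\nabla\psi-\int_\Omega\gamma\nabla V\cdot\nabla\frac{u\psi}V .$$
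The last integral vanishes. Indeed, $\gamma\nabla V$ is bounded, divergence free and supported in the closed cylinder. We may therefore multiply $u\psi/V$ by a cutoff that equals $1$ near the cylinder and $0$ near $\Sigma$. The product lies in $W_0^{1,1}(\Omega)$.

Division by $V$ is a bijection of $H_0^1(\Omega)$, and it leaves unchanged every trace supported in $\Sigma$. So if $u$ solves the equation for $\gamma$ and has such a trace, then $u/V$ solves the equation for $V^2\gamma$ with the same trace. The displayed identity shows that the two local boundary forms agree. ∎
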